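\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FX}{F\langle X\rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}

\title{Polynomial bounds for Lie nilpotency and for the radical of a T-ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a field of characteristic $0$ and let $I$ be a nonzero T-ideal of the free associative $F$-algebra, generated by polynomials of degree at most $d$. Let $\sqrt I$ be the intersection of the verbally prime T-ideals that contain $I$. Kemer proved that some power of $\sqrt I$ lies in $I$.

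We show that the exponent of this power can be bounded by a polynomial in $d$. It follows that an $n$-Engel associative algebra is Lie nilpotent of class polynomial in $n$, and that an algebra with an identity of degree $d$ satisfies all identities of a matrix algebra over the Grassmann algebra of size polynomial in $d$. We also obtain a polynomial form of the Razmyslov--Kemer--Braun theorem: the Jacobson radical of the relatively free algebra of rank $r$ defined by $I$ has nilpotency index at most $r\,d^{O(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $F$ is a field of characteristic $0$. We write $\FX$ for the free unital associative $F$-algebra on $X=\{x_1,x_2,\dots\}$ and $\FX^+$ for the ideal of polynomials without constant term. Commutators $[a_1,\dots,a_n]$ are left-normed, and $T^{(n)}$ is the ideal of $\FX$ generated by those of length $n$. Algebras with identities are not assumed to have a unit, so a \emph{T-ideal} is an ideal contained in $\FX^+$ that is stable under substitution of elements of $\FX^+$ for the variables. The T-ideal of identities of an algebra $R$ is denoted by $\Id(R)$.

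Etingof, Kim and Ma \cite{EKM09} asked which products $T^{(m)}T^{(n)}$ vanish modulo $T^{(m+n-1)}$. Bapat and Jordan \cite{BJ13} showed that the product vanishes when $m$ or $n$ is odd. Deryabina and Krasilnikov \cite{DK17} showed that it does not vanish otherwise, by evaluating it in a tensor product of two Grassmann algebras. One can ask the same kind of question with an arbitrary identity in place of the long commutator: which products vanish, and how many factors are needed?

The first half of this question was answered by Kemer. Let $E=E_0\oplus E_1$ be the infinite-dimensional unital Grassmann algebra. Let $M_{a,b}(E)\subset M_{a+b}(E)$ consist of the matrices with entries from $E_0$ in the two diagonal blocks, of sizes $a$ and $b$, and from $E_1$ elsewhere. Let $\mathcal K$ be the list of algebras
\[
M_{a,b}(E)\quad (a\ge 1,\ a\ge b\ge 0),\qquad M_a(E)\quad (a\ge1).
\]
Their ideals of identities are the nontrivial verbally prime T-ideals. The \emph{radical} $\sqrt I$ of a T-ideal $I$ is the intersection of the ideals $\Id(R)$ over all $R\in\mathcal K$ that satisfy $I$. If there is no such $R$, then $\sqrt I=\FX^+$.

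\begin{theorem}[see \cite{Kemer85,Kemer91}]\label{kemer}
If $I$ is a nonzero T-ideal, then $(\sqrt I)^{M}\subset I$ for some $M$.
\end{theorem}

Several basic results on PI-algebras are special cases or direct consequences of Theorem \ref{kemer}. Among them are the Nagata--Higman theorem, the Lie nilpotency of Engel algebras \cite{Kemer80a}, and the nilpotency of the Jacobson radical of a relatively free PI-algebra of finite rank \cite{Razmyslov74a,Kemer80b,Braun84}. For the identity $x^d=0$, Razmyslov \cite{Razmyslov74b} proved in 1974 that one can take $M=d^2$. His argument depends on the fact that $x^d$ is the Cayley--Hamilton polynomial with all traces set to zero.

In this paper we prove a polynomial bound for all identities.

\begin{theorem}\label{main}
There is an absolute integer constant $C$ with the following property. Put $\beta(d)=Cd^{129}$. If $I$ is a nonzero T-ideal generated by polynomials of degree at most $d$, then
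\[
(\sqrt I)^{\beta(d)}\subset I .
\]
\end{theorem}

For commutators this has the following consequences.

\begin{theorem}\label{commutators}
Let $R$ be an associative $F$-algebra.

i) If $R$ satisfies the Engel identity $[y,x,\dots,x]=0$, in which $x$ occurs $n$ times, then $R$ is Lie nilpotent of class at most $(2n-1)\beta(n+1)$.

ii) Suppose that $R$ satisfies an identity of degree $d$ that fails in $M_2(F)$. Then $R$ is Lie solvable of derived length at most $3+\lceil\log_2\beta(d)\rceil$. If the identity also fails in $M_{1,1}(E)$, then $\bigl(T^{(3)}\bigr)^{\beta(d)}\subset\Id(R)$.
\end{theorem}

Theorem \ref{main} also bounds the size of the matrices needed to represent a variety.

\begin{theorem}\label{matrices}
Let $I$ be as in Theorem \ref{main} and let $R$ be an algebra that satisfies $I$.

i) $R$ satisfies all identities of $M_s(E)$, where $s=d\beta(d)$. If $I$ contains the standard polynomial of degree $d$, then $R$ satisfies all identities of $M_s(F)$.

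ii) The Jacobson radical of the relatively free algebra of rank $r$ defined by $I$ is nilpotent of index at most $rd^2\beta(d)$.

iii) If $R$ is generated by $r$ elements, then $R$ satisfies all identities of $M_s(F)$, where $s=rd^3\beta(d)$. In particular, it satisfies the Capelli identity of order $s^2+1$.
\end{theorem}

\bigskip
\noindent
\textbf{Remarks.}
1. We have not tried to optimize the exponent $129$, and we do not determine the best one. It is at least $2$, by Kuzmin's lower bound $d(d+1)/2$ for the identity $x^d=0$ \cite{Kuzmin75}. The best bound in Theorem \ref{commutators} i) is also at least quadratic; see the end of the paper. The logarithmic order in Theorem \ref{commutators} ii) is exact, because Lie solvability of length $t$ is an identity of degree $2^t$. The linear dependence on $r$ in Theorem \ref{matrices} ii) is exact, because the $r$-generated Grassmann algebra has a nonzero product of $\lfloor r/2\rfloor$ commutators.

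2. Theorem \ref{commutators} i) has no analogue for abstract Lie algebras. An $n$-Engel Lie algebra over $F$ is nilpotent by Zelmanov's theorem \cite{Zelmanov88}, but Adian and Repin \cite{AR86} showed that its class can be exponential in $n$.

3. As far as we know, no polynomial bound was available in Theorems \ref{main}, \ref{commutators} i) or \ref{matrices}. For example, Kemer's argument \cite{Kemer80b} gives an $r$-generated PI-algebra a Capelli identity of order $r^{d^{O(1)}}$; see \cite{KKR16} for an account. For nil algebras more is known. Razmyslov's bound was recently lowered to $d^2-2$ for $d\ge3$ by Goel \cite{Goel26}, and Domokos \cite{Domokos18} gave a polynomial bound for finitely generated nil algebras in positive characteristic. For the related Shirshov height there is a quasi-polynomial bound of Belov and Kharitonov \cite{BK12}.

4. Several ideas in the proof come from earlier work. Ideals attached to Young diagrams were used by Amitsur and Regev \cite{AmR82}. The construction of traces in Lemma \ref{hook} is a super version of the method of Razmyslov and Zubrilin \cite{Razmyslov74a,Zubrilin95}, and the passage to superalgebras is Kemer's. Deducing an effective Nullstellensatz from a \L ojasiewicz inequality and a theorem of Skoda type is familiar from commutative algebra \cite{Brownawell87}. The enlargement of orders in Lemma \ref{orders} resembles Kirwan's successive blow-ups \cite{Kirwan85}.

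The usual trace argument spends several alternating sets of variables to produce one larger set, and iterating it gives exponential bounds. We avoid this loss by keeping the size of the Young diagram fixed and moving one box at a time towards the diagonal. This is made possible by a norm estimate for Jucys--Murphy elements, Lemma \ref{estimate}.

\section{Proofs of Theorems \ref{main}, \ref{commutators} and \ref{matrices}}

We begin with notation and six lemmas. Fix $I$ and $d\ge2$ as in Theorem \ref{main} and put
\[
J=\sqrt I,\qquad A=\FX/I,\qquad A^+=\FX^+/I .
\]
The T-ideal $I$ is generated by multilinear polynomials of degree at most $d$. The radical commutes with extension of scalars, so in proving Theorem \ref{main} we assume that $F$ is algebraically closed.

Let $S=S_0\oplus S_1$ be an associative superalgebra. A multilinear polynomial $f$ of degree $n$ defines a map $f_S:S^{\otimes n}\to S$, in which the factors are permuted according to the sign rule. We have $f_S=0$ if and only if $f$ is an identity of the Grassmann envelope $S_0\otimes E_0+S_1\otimes E_1$. Let $I(S)$ be the sum of the images of the maps $f_S$ with $f\in I$. It is a graded ideal of $S$. Define $J(S)$ in the same way.

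Over an algebraically closed field of characteristic $0$, a finite-dimensional superalgebra is the direct sum of its radical and a semisimple graded subalgebra, and the Grassmann envelopes of the simple superalgebras are the algebras of the list $\mathcal K$ (see \cite[Chapter 3]{GZ05}). Hence, for a finite-dimensional semisimple superalgebra $S$ over an algebraically closed extension of $F$,
\begin{equation}\label{ss}
I(S)=0\quad\Longrightarrow\quad J(S)=0 .
\end{equation}

In the first four lemmas $k,l\ge0$ are integers with $j=k+l\ge1$, $V$ is a superspace of dimension $(k|l)$, and $W=\End(V)$. Thus $W$ is $M_j(F)$ with a grading. The symbol $\tr$ always denotes the ordinary trace.

\begin{lemma}[see \cite{Razmyslov74b}]\label{words}
A product $y_1\cdots y_{j^2}$ of $j\times j$ matrices over a commutative $F$-algebra is an $F$-linear combination of expressions $\tr(w_1)\cdots\tr(w_t)\,w_0$. Here $t\ge1$, the words $w_1,\dots,w_t$ are nonempty, and the words $w_0,\dots,w_t$ together contain each $y_i$ exactly once.
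\end{lemma}

\begin{proof}
By Razmyslov's bound, $x_1\cdots x_{j^2}$ is a sum of polynomials $az^jb$ with $z\in\FX^+$. Rewrite each $z^j$ by the Cayley--Hamilton theorem and take the multilinear component.
\end{proof}

\begin{lemma}\label{orders}
Let $F'\supset F$ be an algebraically closed field and let $\mathcal O=F'[[\pi]]$, with valuation $v$ normalized by $v(\pi)=1$. Let $\Lambda$ be a graded $\mathcal O$-subalgebra of $W\otimes\mathcal O$. Suppose that $u\in J(\Lambda)$ and $v(\tr u)=\theta<\infty$. Then some element of $I(\Lambda)$ has trace of valuation at most $(d+1)j^4\theta$.
\end{lemma}

\begin{proof}
At any stage we may adjoin a root of $\pi$ to $\mathcal O$, extend $v$, and replace all modules by their spans. This changes neither the hypothesis nor the conclusion.

By an \emph{order} we mean a graded $\mathcal O$-subalgebra $\Lambda'$ of $W\otimes\mathcal O[\pi^{-1}]$ that is finitely generated as a module. The traces of its elements lie in $\mathcal O$. Let $\rad\Lambda'$ be the preimage of the radical of $\Lambda'/\pi\Lambda'$. The traces of elements of $\rad\Lambda'$ have positive valuation. By lifting a semisimple part successively through the algebras $\Lambda'/\pi^n\Lambda'$ we obtain
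\[
\Lambda'=S\oplus\rad\Lambda',
\]
where $S$ is a semisimple graded $F'$-subalgebra of dimension at most $j^2$. The trace takes values in $F'$ on $S$, and the form $\tr(ss')$ is nondegenerate on $S$ because the characteristic is $0$.

Suppose that $\Lambda\subset\Lambda'$ and $I(S)=0$. We claim that there is an order $\Lambda''$ with
\[
\Lambda'\subset\Lambda''\subset\pi^{-j^2\theta}\Lambda'
\]
whose semisimple part has dimension greater than $\dim S$.

Put $\mathfrak n=\{y\in\Lambda'\mid\tr(yS)=0\}$. This is a graded $S$-bimodule, and $\Lambda'=\mathcal OS\oplus\mathfrak n$. Let $\eta\ge0$ be the minimum of $v(\tr w)/n$ over all products $w$ of $n$ elements of $\mathfrak n$, where $1\le n\le j^2$. By Lemma \ref{words} and induction, $v(\tr w)\ge n\eta$ for all $w\in\mathfrak n^n$ and all $n\ge1$. By (\ref{ss}) we have $J(S)=0$, so $u\in J(\Lambda')\subset\sum_{n\ge1}\mathfrak n^n$. Hence $\eta\le\theta$, and in particular $\eta$ is a rational number. Put
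\[
\Lambda''=\mathcal OS+\sum_{n=1}^{j^2}(\pi^{-\eta}\mathfrak n)^n .
\]
This is an order by Lemma \ref{words}, and it satisfies the required inclusions. It contains $S$. If its semisimple part is no larger, then $\Lambda''=S\oplus\rad\Lambda''$. Since $\pi^{-\eta}\mathfrak n$ is orthogonal to $S$, it then lies in $\rad\Lambda''$. So all products of its elements have traces of positive valuation, contrary to the choice of $\eta$. The claim is proved.

Starting from $\Lambda$ and applying the claim at most $j^2$ times, we reach an order contained in $\pi^{-j^4\theta}\Lambda$ whose semisimple part $S$ has $I(S)\ne0$. There are then a multilinear $f\in I$ of degree $n\le d$ and homogeneous $s_0,\dots,s_n\in S$ such that $\tr\bigl(s_0f_S(s_1\otimes\dots\otimes s_n)\bigr)$ is a nonzero element of $F'$. It remains to replace each $s_i$ by $\pi^{j^4\theta}s_i\in\Lambda$.
\end{proof}

If $f$ is multilinear in $n'$ of the variables $x_1,\dots,x_n$, let
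\[
f^\sharp:W^{\otimes n}\to W^{\otimes(n-n'+1)}
\]
be the map that applies $f_W$ to the corresponding factors and keeps the others. The next lemma is an effective Nullstellensatz for T-ideals.

\begin{lemma}\label{null}
Let $m\ge(d+1)j^{14}$ and let $u\in J^m$ be multilinear in $x_1,\dots,x_n$. Then $u_W$ vanishes on the intersection of the kernels of the maps $f^\sharp$, $f\in I$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the free supercommutative algebra on the superspace $W^*\otimes W$. For homogeneous $w\in W$, let $\xi(w)\in W\otimes\mathcal C$ be the generic matrix with coordinates $\varphi\otimes w$ $(\varphi\in W^*)$. It has the parity of $w$. Let $\mathcal R$ be the superalgebra generated by these matrices. Let $\mathfrak a$ be the ideal of $\mathcal C$ generated by the entries of the elements of $I(\mathcal R)$, and let $\mathfrak o$ be the ideal generated by the odd variables. There are fewer than $j^4$ odd variables, so $\mathfrak o^{j^4}=0$. The ring $\mathcal C/\mathfrak o$ is a polynomial ring in at most $j^4$ variables.

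Let $\mathfrak b$ be the image of $\mathfrak a$ in $\mathcal C/\mathfrak o$. Let $\mathfrak t\subset\mathcal C/\mathfrak o$ be the ideal generated by the traces of the images of the elements of $J(\mathcal R)$. Put $e=(d+1)j^4$. A discrete valuation ring containing $\mathcal C/\mathfrak o$ embeds, with its valuation, in a ring $\mathcal O=F'[[\pi]]$. Lemma \ref{orders}, applied to the $\mathcal O$-span of the image of $\mathcal R$, gives $v(\mathfrak b)\le e\,v(\mathfrak t)$. By the valuative criterion \cite[Section 6.8]{HS06}, $\mathfrak t^e$ lies in the integral closure of $\mathfrak b$.

The Brian\c con--Skoda theorem (see \cite{LS81} and \cite[Chapter 13]{HS06}) states that in a regular ring of dimension at most $t$, where $t\ge1$, the integral closure of $\mathfrak b^t$ lies in $\mathfrak b$. Hence $\mathfrak t^{ej^4}\subset\mathfrak b$. By Lemma \ref{words}, the entries of the elements of $J(\mathcal R)^{j^2}$ map into $\mathfrak t$. So the entries of the elements of $J(\mathcal R)^{ej^6}$ lie in $\mathfrak a+\mathfrak o$, and those of the elements of $J(\mathcal R)^{ej^{10}}$ lie in $\mathfrak a$. In particular, every value of $u$ on the matrices $\xi(w)$ has entries in $\mathfrak a$.

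Now let $U\subset(W^{\otimes n})^*$ be the $S_n$-module spanned by the functionals that factor through one of the maps $f^\sharp$. Let $U'$ be the $S_n$-module generated by $U$ and the functionals $\varphi\circ u_W$ $(\varphi\in W^*)$. We must show that $U'=U$. The component of degree $n$ of $\mathcal C$ is the space of coinvariants $\bigl((W^{\otimes n})^*\otimes W^{\otimes n}\bigr)_{S_n}$. The ideal $I(\mathcal R)$ is spanned by the values of multilinear elements of $I$ on the matrices $\xi(w)$, so the component of degree $n$ of $\mathfrak a$ lies in $(U\otimes W^{\otimes n})_{S_n}$. Therefore
\[
\bigl((U'/U)\otimes W^{\otimes n}\bigr)_{S_n}=0 .
\]
Every irreducible constituent of $U'/U$ occurs in $(W^{\otimes n})^*$, so $U'/U=0$.
\end{proof}

For a finite set $\Omega$, whose elements we call \emph{strands}, put $H_\Omega=A^{\otimes\Omega}\rtimes\mathrm{Sym}(\Omega)$. We write $H_n$ when $\Omega=\{1,\dots,n\}$. The element $a\in A$ placed on the strand $i$ is denoted by $a^{(i)}$, so $\sigma a^{(i)}\sigma^{-1}=a^{(\sigma(i))}$. If $\Omega\subset\Omega'$, then $H_\Omega\subset H_{\Omega'}$. For a partition $\lambda\vdash n$, let $e_\lambda\in FS_n$ be the corresponding central idempotent. By the branching rule, the ideal generated by $e_\lambda$ in $FS_{n'}$, $n'\ge n$, is the sum of the blocks of the partitions that contain $\lambda$.

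Let $\rho$ be the rectangle with $k+1$ rows and $l+1$ columns, let $q=(k+1)(l+1)$, and let $\kappa\vdash q-1$ be obtained from $\rho$ by deleting its corner box. We need two facts about $\mathfrak g=\mathfrak{gl}(V)$.

(a) The map $FS_n\to\End_{\mathfrak g}(V^{\otimes n})$ is surjective, and its kernel is the sum of the blocks of the partitions that contain $\rho$ \cite{Sergeev85,BR87}.

(b) A typical simple module is projective and injective in the category of finite-dimensional $\mathfrak g$-modules that are semisimple over $\mathfrak g_0$ \cite{Kac78,Brundan03}. Hence so is its tensor product with any module in this category.

The simple summands of $e_\kappa V^{\otimes(q-1)}$ are typical. Indeed, $\kappa$ contains the $k\times l$ rectangle, and the $kl$ numbers that must be nonzero for typicality are the hook lengths in $\kappa$ of the boxes of this rectangle.

\begin{lemma}\label{hook}
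Let $m\ge(d+1)j^{14}$, $p=q+3$ and $c=1+p(q-1)$. For every $u\in J^m$, the element $u\otimes e_\kappa^{\otimes p}$ of $H_c$ lies in the ideal generated by $e_\rho$.
\end{lemma}

\begin{proof}
The assertion is preserved by substitutions, so we may assume that $u$ is multilinear in $x_1,\dots,x_n$.

Step 1. We first prove a relation that involves formal traces. Let $Z$ be the polynomial algebra in symbols $t(w)$, where $w$ runs over the nonempty words in $X$ up to rotation. Put $t(1)=k-l$ and extend $t$ linearly to $\FX$. Let
\[
\widetilde H_\Omega=Z\otimes\bigl(\FX^{\otimes\Omega}\rtimes\mathrm{Sym}(\Omega)\bigr).
\]
This algebra is spanned by permutation diagrams together with closed loops, the strands and the loops being labelled by words. Closing the strand $i$ defines a map $\cl_i:\widetilde H_\Omega\to\widetilde H_{\Omega\setminus\{i\}}$. It is the homomorphism of $\widetilde H_{\Omega\setminus\{i\}}$-bimodules determined by
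\begin{equation}\label{closing}
\cl_i(a^{(i)})=t(a),\qquad\cl_i\bigl((i\ i')\bigr)=1\quad(i'\ne i).
\end{equation}
Different closings commute.

An element of $\widetilde H_q$ that is multilinear in $x_1,\dots,x_n$ defines a $\mathfrak g$-homomorphism $W^{\otimes n}\to\End(V^{\otimes q})$, with $t$ interpreted as the supertrace. Every such element is obtained by closing the last $n$ strands of
\[
x_1^{(q+1)}\cdots x_n^{(q+n)}\,\omega,\qquad\omega\in FS_{q+n},
\]
and the homomorphism corresponds by duality to the action of $\omega$ on $V^{\otimes(q+n)}$. So by (a) every even $\mathfrak g$-homomorphism arises in this way, for every $n$. Moreover, if the homomorphism is zero, then $\omega$ is a combination of elements $\sigma e_\rho^Y$, where $e^Y_\rho$ is the copy of $e_\rho$ on a set $Y$ of $q$ strands. In each term we can close the strands outside $Y$ first. Thus a multilinear element that defines the zero map is a sum of elements of the form
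\begin{equation}\label{trivial}
\cl_{i_1}\cdots\cl_{i_s}(h\,e_\rho^Y),\qquad s\le q .
\end{equation}

The homomorphism defined by $u\otimes e_\kappa\in\widetilde H_q$ takes values in $\Hom(V^{\otimes q},V\otimes e_\kappa V^{\otimes(q-1)})$, which is injective by (b). By Lemma \ref{null} it vanishes on the kernel of the direct sum of finitely many maps $f^\sharp$, $f\in I$. Hence it equals $\sum_fg_f\circ f^\sharp$ for some even $\mathfrak g$-homomorphisms $g_f$. Each $g_f$ is given by diagrams, and composing with $f^\sharp$ amounts to substituting $f$ for a variable. We conclude that in $\widetilde H_q$
\begin{equation}\label{formal}
u\otimes e_\kappa=g+g',
\end{equation}
where $g$ is a sum of diagrams in which some strand or loop has a label from $I$, and $g'$ is a sum of elements (\ref{trivial}).

Step 2. Now we realize the traces inside the algebras $H_\Omega$. Write $\equiv$ for congruence modulo the ideal generated by $e_\rho$. The irreducible representation $\rho$ of $S_q$ restricts to the representation $\kappa$ of $S_{q-1}$. Hence $e_\rho e_\kappa=e_\rho$, and the part of $e_\rho$ supported on $S_{q-1}$ is $e_\kappa/q$. It follows that
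\begin{equation}\label{cramer}
e_\kappa-q\,e_\rho=\sum_ra_r\,(1\ q)\,b_r\qquad\text{for some }a_r,b_r\in e_\kappa FS_{q-1}.
\end{equation}
Let both sides act on $V^{\otimes q}$ and take the supertrace over the last factor. Since $FS_{q-1}$ acts faithfully on $V^{\otimes(q-1)}$, we get $\sum_ra_rb_r=(k-l)e_\kappa$.

A \emph{block} is an ordered set $K$ of $q-1$ strands. For $b\in FS_{q-1}$, let $b^K$ be the copy of $b$ on $K$. Given $i\in\Omega$, choose a block $K$ whose first strand is $i$ and whose other strands are new. Define
\[
\Tr_i:H_\Omega\to H_{\Omega\cup K},\qquad\Tr_i(h)=\sum_ra_r^K\,h\,b_r^K,
\]
and put $\tau_K(a)=\Tr_i(a^{(i)})$. The map $\Tr_i$ preserves $\equiv$ and is a homomorphism of $H_{\Omega\setminus\{i\}}$-bimodules. We have $\tau_K(a)e_\kappa^K=e_\kappa^K\tau_K(a)=\tau_K(a)$, and by (\ref{cramer})
\begin{equation}\label{yank}
\Tr_i\bigl((i\ i')\bigr)\equiv e_\kappa^K,\qquad\tau_K(1)=(k-l)e_\kappa^K .
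\end{equation}
Let $K,K'$ be disjoint blocks with first strands $i,i'$. The maps $\Tr_i$ and $\Tr_{i'}$ commute. Applying them in the two orders to the element $a^{(i)}(i\ i')b^{(i)}=b^{(i')}(i\ i')a^{(i')}$, we find that
\begin{equation}\label{exchange}
\tau_K(ab)\,e_\kappa^{K'}\equiv e_\kappa^K\,\tau_{K'}(ba).
\end{equation}
So, after multiplication by $e_\kappa^Ke_\kappa^{K'}$, we have $\tau_K(a)\equiv\tau_{K'}(a)$ and $\tau_K(ab)\equiv\tau_K(ba)$. In the same sense the elements $\tau_K(a)$ commute with each other, because $\tau_K(a)$ commutes with $\tau_{K'}(b)$.

Consequently, for $s\ge2$ disjoint blocks $K_1,\dots,K_s$ outside $\Omega$, the formula
\[
\Psi_s\bigl(t(w_1)\cdots t(w_r)\,h\bigr)=h\,\tau_{K_1}(w_1)\cdots\tau_{K_1}(w_r)\,e_\kappa^{K_1}\cdots e_\kappa^{K_s}
\]
defines a linear map from $\widetilde H_\Omega$ to $H_{\Omega\cup K_1\cup\dots\cup K_s}$ modulo $\equiv$. Here $h$ is a diagram without loops, and all labels are reduced modulo $I$. By (\ref{closing}), (\ref{yank}) and (\ref{exchange}),
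\[
\Tr_i\Psi_s(h)\equiv\Psi_{s+1}(\cl_ih)\qquad\text{for all }h\in\widetilde H_\Omega .
\]
Since $\Psi_2(he_\rho^Y)\equiv0$, the map $\Psi_{q+2}$ annihilates all elements (\ref{trivial}). It also annihilates the diagrams with a label from $I$. Applying it to (\ref{formal}), we obtain $u\otimes e_\kappa^{\otimes(q+3)}\equiv0$.
\end{proof}

The \emph{content} $\ct(b)$ of a box $b$ of a Young diagram is its column number minus its row number. For a function $\psi:\mathbb R\to\mathbb R$ put $\psi(\lambda)=\sum_{b\in\lambda}\psi(\ct(b))$. Let $L_s=\sum_{r<s}(r\ s)$ be the Jucys--Murphy elements. In Young's basis they are diagonal, with the contents as eigenvalues (see \cite{OV96}). So the element
\[
\Gamma=\psi(L_1)+\dots+\psi(L_n)\in\mathbb RS_n
\]
is central, and $\Gamma e_\lambda=\psi(\lambda)e_\lambda$. Below, the norm of a matrix is its operator norm.

\begin{lemma}\label{estimate}
Suppose that $\|\psi(P)-\psi(Q)\|\le\ell\,\|P-Q\|$ for all real symmetric matrices $P,Q$ of equal size. Let $0\le c\le n$, and let $\mu,\nu\vdash n$ satisfy
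\[
\psi(\mu)-\psi(\nu)>3\ell c\sqrt{cn}.
\]
Let $\mathcal N$ be the ideal of $H_n$ generated by all $e_{\nu'}$ such that $\nu'$ is obtained from $\nu$ by moving one box and $\psi(\nu')>\psi(\nu)$. Then $e_\mu H_c\,e_\nu\subset\mathcal N$. This holds with any unital $\mathbb Q$-algebra in place of $A$.
\end{lemma}

\begin{proof}
We use induction on $c$. For $c=0$ we have $e_\mu e_\nu=0$. Let $c\ge1$ and $n_i=n-c+i$. Permutations commute with $e_\mu$ and $e_\nu$, so it suffices to show that $e_\mu he_\nu\in\mathcal N$ for
\[
h=z_1^{(n_1)}\cdots z_c^{(n_c)} .
\]
We may assume that $A$ is the free $\mathbb Q$-algebra on $z_1,\dots,z_c$, and then extend scalars to $\mathbb R$.

Let $\mathcal H$ be the part of $H_n$ that is multilinear in $z_1,\dots,z_c$. Declare its basis of elements $(w_1\otimes\dots\otimes w_n)\sigma$, where the $w_s$ are words, to be orthonormal. Let $\mathcal E$ be the span of the basis elements in which all words have length at most $1$, that is, of the elements $\sigma h\sigma'$. The other basis elements have fewer than $c$ nonempty words, so $e_\mu\mathcal E^\perp e_\nu\subset\mathcal N$ by induction. Suppose that the lemma fails. Then $e_\mu\mathcal He_\nu$ contains a unit vector $\xi$ orthogonal to $\mathcal N\cap\mathcal H$, and necessarily $\xi\in\mathcal E$.

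Fix $i$. Let $\mathcal H_i\supset\mathcal E$ be the span of the basis elements in which $z_i$ is the last letter of its word. These are the elements $h'z_i^{(n)}\sigma$, where $h'$ is a basis element of the analogous space $\mathcal H'$ in the other $c-1$ variables. This identifies $\mathcal H_i$ with $\mathcal H'\otimes_{\mathbb RS_{n-1}}\mathbb RS_n$. Since $L_n$ is a sum of involutions and commutes with $S_{n-1}$, the formulas
\[
P_i(h'z_i^{(n)}\sigma)=h'L_nz_i^{(n)}\sigma,\qquad Q_i(h'z_i^{(n)}\sigma)=h'z_i^{(n)}L_n\sigma
\]
define symmetric operators on $\mathcal H_i$. They commute with the left and right actions of $S_n$. As $z_i^{(n)}$ commutes with $L_1,\dots,L_{n-1}$, we have
\[
\bigl(\psi(P_i)-\psi(Q_i)\bigr)(h'z_i^{(n)}\sigma)=h'\,[\Gamma,z_i^{(n)}]\,\sigma .
\]
So this operator acts on $\mathcal H'e_{\nu'}z_i^{(n)}e_\nu\,\mathbb RS_n$ as the scalar $\psi(\nu')-\psi(\nu)$. These subspaces span $\mathcal H_ie_\nu$. Such a subspace is zero unless $\nu$ and $\nu'$ contain a common partition of $n-1$. Hence the eigenvectors in $\mathcal H_ie_\nu$ with positive eigenvalues lie in $\mathcal N$, and
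\begin{equation}\label{negative}
\bigl\langle\xi,\bigl(\psi(P_i)-\psi(Q_i)\bigr)\xi\bigr\rangle\le0 .
\end{equation}

In the same way, on $\mathcal E\cong\mathbb RS_n\otimes_{\mathbb RS_{n-c}}\mathbb RS_n$ we have symmetric operators
\[
P_i'(\sigma h\sigma')=\sigma L_{n_i}h\sigma',\qquad Q_i'(\sigma h\sigma')=\sigma hL_{n_i}\sigma' .
\]
The operator $\sum_i\bigl(\psi(P_i')-\psi(Q_i')\bigr)$ is the commutator with $\Gamma$, so
\begin{equation}\label{total}
\sum_{i=1}^c\bigl\langle\xi,\bigl(\psi(P_i')-\psi(Q_i')\bigr)\xi\bigr\rangle=\psi(\mu)-\psi(\nu).
\end{equation}

Let us compare the two families of operators. We have $Q_ih=h\sum_{r\ne n_i}(r\ n_i)$. So $Q_i$ preserves $\mathcal E$, and there it differs from $Q_i'$ by a sum of fewer than $c$ permutation matrices. Next, let $h_i$ be $h$ with the factor $z_i^{(n_i)}$ omitted. Then
\[
P_ih=\sum_{r\ne n_i}h_i\,(r\ n_i)\,z_i^{(n_i)} .
\]
The terms with $r\le n-c$ equal $(r\ n_i)h$. In each of the other $c-1$ terms two letters lie on one strand, so these terms belong to $\mathcal E^\perp$. Write $P_i$ as a block matrix for the decomposition $\mathcal H_i=\mathcal E\oplus(\mathcal H_i\cap\mathcal E^\perp)$. Its first diagonal block differs from $P_i'$ by a sum of fewer than $c$ permutation matrices. The block that maps $\mathcal E$ to its complement has nonnegative entries, column sums at most $c$ and row sums at most $n$, so its norm is at most $\sqrt{cn}$. Thus $P_i$ is within $c+\sqrt{cn}$ of a symmetric block diagonal operator with first block $P_i'$.

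It follows that the $i$-th term of (\ref{total}) exceeds the left side of (\ref{negative}) by at most $\ell(2c+\sqrt{cn})\le3\ell\sqrt{cn}$. Hence $\psi(\mu)-\psi(\nu)\le3\ell c\sqrt{cn}$, a contradiction.
\end{proof}

We shall apply Lemma \ref{estimate} to cutoff functions. Fix a smooth function $\phi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $B\ge0$ and $G>0$ put
\begin{equation}\label{cutoff}
\psi(x)=\phi\Bigl(\frac{x+B+2G}{G}\Bigr)-\phi\Bigl(\frac{x-B-G}{G}\Bigr).
\end{equation}
Then $\psi(x)=1$ for $|x|\le B+G$ and $\psi(x)=0$ for $|x|\ge B+2G$. Write $\psi(x)=\int\widehat\psi(t)e^{\mathrm itx}\,dt$. The derivative $\psi'$ is a difference of two translates of $\phi'(x/G)/G$, so $\int|t\,\widehat\psi(t)|\,dt\le C_0/G$ with an absolute constant $C_0$. Since $\|e^{\mathrm itP}-e^{\mathrm itQ}\|\le|t|\,\|P-Q\|$, the function $\psi$ satisfies the hypothesis of Lemma \ref{estimate} with $\ell=C_0/G$.

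Choose an integer $C_1\ge1$ with $3C_0\sqrt{112/C_1}<1$, and put
\[
D=12d^4,\qquad G=C_1D^{14},\qquad N=13D^2G,\qquad m=(d+1)(2D)^{14}.
\]
Then
\begin{equation}\label{small}
3\,\frac{C_0}{G}\,c\sqrt{c(N+1)}<1\qquad\text{for all }c\le2D^4 .
\end{equation}
For a partition $\lambda$ put $\Phi(\lambda)=\sum_{b\in\lambda}|\ct(b)|$.

\begin{lemma}\label{step}
Suppose that $\lambda\vdash N$ does not contain the $D\times D$ square. Let $\mathcal M$ be the ideal of $H_{N+1}$ generated by all $1\otimes e_\mu$ such that $\mu\vdash N$ and $\Phi(\mu)\le\Phi(\lambda)-G$. Then $u\otimes e_\lambda\in\mathcal M$ for every $u\in J^m$.
\end{lemma}

\begin{proof}
The Frobenius coordinates of $\lambda$ are the nonnegative numbers among $\lambda_i-i$ and $\lambda_i'-i$, where $\lambda'$ is the conjugate partition. There are fewer than $2D$ of them and their sum exceeds $N-D$, so one of them is at least $6DG$. Hence there is an interval $[B,B+3G)\subset[0,6DG)$ that contains none of them. Let $k$ and $l$ be the numbers of indices $i$ with $\lambda_i-i\ge B+3G$ and with $\lambda'_i-i\ge B+3G$, respectively. Then $k,l<D$ and $k+l\ge1$. Define $\rho,\kappa,q,p,c$ for these $k,l$ as in Lemma \ref{hook}. We have $q\le D^2$ and $c\le2D^4\le G$. Let $\psi$ be the function (\ref{cutoff}).

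All partitions $\mu$ compared with $\lambda$ below are such that $\mu\setminus\lambda$ and $\lambda\setminus\mu$ have at most $G$ boxes each. Call a box of one of these differences \emph{outer} if it lies in the first $k$ rows or the first $l$ columns, and \emph{inner} otherwise. By the choice of $B$,
\[
|\ct(b)|>B+2G\ \text{ if $b$ is outer},\qquad|\ct(b)|<B+G\ \text{ if $b$ is inner}.
\]
So $\psi(\ct(b))$ is $0$ for outer boxes and $1$ for inner boxes. The outer boxes in the first $k$ rows share no row or column with those in the first $l$ columns.

Removing an outer box from $\lambda$ and adding an inner box lowers $\Phi$ by at least $G$. Hence $e_\nu\in\mathcal M$ whenever $\nu\vdash N+1$ contains a partition obtained in this way. This applies in two cases:
\begin{enumerate}
\item[(A)] $\nu$ is $\lambda$ with one inner box added;
\item[(B)] $\nu$ is $\lambda$ with one inner box and one outer box added, and one outer box removed.
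\end{enumerate}
In case (A) delete from $\nu$ the last box of row $k$, or of column $l$ if $k=0$. In case (B) delete the added outer box. These deletions are possible because inner and outer boxes are never adjacent.

Remove $l+1$ boxes from each of the first $k$ rows of $\lambda$ and one box from each of the first $l$ columns. By the Littlewood--Richardson rule, the skew representation of the first part contains the $k\times(l+1)$ rectangle, and that of the second part contains a row of length $l$. So the skew representation of the whole contains $\kappa$. Perform this removal $p$ times and call the resulting partition $\alpha$. Then
\[
\varepsilon=(e_\kappa^{\otimes p}\otimes e_\alpha)\,e_\lambda\ne0
\]
in $FS_N$. The algebra $FS_Ne_\lambda$ is simple, and $u\otimes1$ commutes with $1\otimes FS_N$. So it suffices to prove that $u\otimes\varepsilon\in\mathcal M$.

Place $H_c$ on the first $c$ strands and $e_\alpha$ on the remaining $N+1-c$ strands, so that $e_\alpha$ commutes with $H_c$. By Lemma \ref{hook}, it suffices to prove that $e_\rho e_\alpha h\,(1\otimes e_\lambda)\in\mathcal M$ for all $h\in H_c$. This element is the sum of the terms
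\begin{equation}\label{term}
e_\rho\,e_\alpha\,e_\mu\,h\,e_\nu\,(1\otimes e_\lambda),\qquad\mu,\nu\vdash N+1,\quad\mu\supset\alpha,\quad\nu\supset\lambda .
\end{equation}

Suppose that $\mu\setminus\lambda$ has no inner box. Then the skew representation $\mu/\alpha$ of $S_c$ is induced from a sum of products of a representation with at most $k$ rows and a representation with at most $l$ columns. All its constituents occur in $V^{\otimes c}$, so $e_\rho$ annihilates it. Hence $e_\rho e_\alpha e_\mu=0$. If the box $\nu\setminus\lambda$ is inner, then $e_\nu\in\mathcal M$ by (A).

In the remaining terms $\psi(\mu)\ge\psi(\lambda)+1=\psi(\nu)+1$, since all boxes of $\lambda\setminus\mu$ are outer. By (\ref{small}) and Lemma \ref{estimate}, $e_\mu he_\nu$ lies in the ideal generated by the idempotents $e_{\nu'}$, where $\nu'$ is obtained from $\nu$ by removing an outer box and adding an inner box. Each such $\nu'$ falls under (A) or (B). Thus all terms (\ref{term}) lie in $\mathcal M$.
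\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The algebra $H_n$ acts on $(A^+)^{\otimes n}$ by left multiplications and permutations of the factors. For $b=(b_0,\dots,b_n)\in A^{n+1}$ define
\[
\pi_b:(A^+)^{\otimes n}\to A,\qquad\pi_b(a_1\otimes\dots\otimes a_n)=b_0a_1b_1\cdots a_nb_n .
\]
For $\lambda\vdash n$, let $A_\lambda$ be the sum over all $b$ of the spaces $\pi_b\bigl(e_\lambda(A^+)^{\otimes n}\bigr)$. It is an ideal of $A$. If $n'\ge n$ and $h$ lies in the ideal of $H_{n'}$ generated by $e_\lambda$, then
\begin{equation}\label{absorb}
\pi_b\bigl(h\,(A^+)^{\otimes n'}\bigr)\subset A_\lambda\qquad\text{for all }b .
\end{equation}
Indeed, $h$ is a sum of elements $(z_1\otimes\dots\otimes z_{n'})\,e_\lambda^Y\,h'$ with $|Y|=n$. The elements $z_i$ and the tensor factors outside $Y$ can be absorbed into $b$. In particular, $A_\mu\subset A_\lambda$ if $\mu\supset\lambda$.

As in \cite{AmR82}, we have $A_\lambda=0$ when $\lambda$ is the $D\times D$ square. Otherwise the corresponding irreducible representation of $S_{D^2}$ would occur in a multilinear component of $A$ of some degree $n\le2D^2+1$. By the bound of Regev and Latyshev (see \cite[Chapter 4]{GZ05}), this component has dimension at most $(d-1)^{2n}\le d^{4D^2+2}$. But by the hook formula the dimension of the representation is at least
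\[
\frac{(D^2)!}{(2D)^{D^2}}\ge\Bigl(\frac D6\Bigr)^{D^2}=2^{D^2}d^{4D^2}>d^{4D^2+2}.
\]
So $A_\lambda=0$ for every $\lambda$ that contains the square.

If $\lambda\vdash N$ does not contain the square, then Lemma \ref{step} and (\ref{absorb}) show that
\[
J^mA^+A_\lambda\subset\sum A_\mu,
\]
where the sum is over all $\mu\vdash N$ with $\Phi(\mu)\le\Phi(\lambda)-G$. Let $A(t)$ be the sum of the ideals $A_\lambda$ with $\lambda\vdash N$ and $\Phi(\lambda)\le N^2-tG$. Then $J^{m+1}A(t)\subset A(t+1)$. Since $0\le\Phi(\lambda)\le N^2$ and $\sum_\lambda e_\lambda=1$, we have $(A^+)^N\subset A(0)$ and $A(t)=0$ for $t>N^2/G$. Therefore
\[
J^{M}\subset I,\qquad M=(m+1)(N^2/G+1)+N .
\]
Finally, $m=O(d^{57})$ and $N\le N^2/G=169\,C_1D^{18}=O(d^{72})$, so $M=O(d^{129})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{commutators}]
i) An algebra from $\mathcal K$ whose matrices have size at least $2$ contains elements $x$ and $y\ne0$ with $[y,x]=y$, so it is not Engel. The remaining algebras $E_0$ and $E$ satisfy $[x_1,x_2,x_3]=0$. Hence the radical of the $n$-Engel T-ideal contains $T^{(3)}$. Let $T$ be the ideal of $R$ generated by the commutators of length $3$. By Theorem \ref{main}, $T^{\beta(n+1)}=0$.

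Let $U$ be one of the bimodules $R/T$, $T/T^2$, $T^2/T^3,\dots$. The operators $z\mapsto[z,a]$ $(a\in R)$ on $U$ form a Lie algebra $\mathfrak l$. It is nilpotent of class at most $2$, because $T$ annihilates $U$ on both sides. The $n$-th power of every element of $\mathfrak l$ is zero, so symmetrized products of $n$ or more elements of $\mathfrak l$ vanish. By the Poincar\'e--Birkhoff--Witt theorem, a product of $2n-1$ elements of $\mathfrak l$ is a combination of symmetrized products of Lie monomials in these elements, of total degree $2n-1$. A nonzero monomial has degree at most $2$, so at least $n$ of them are needed, and the product is zero. Thus any $(2n-1)\beta(n+1)$ successive commutations annihilate $R$.

ii) The only algebras in $\mathcal K$ that do not contain $M_2(F)$ are $E_0$, $E$ and $M_{1,1}(E)$. They are Lie solvable of derived length at most $3$. Let $J$ be the radical of the T-ideal generated by the given identity. Then $J$ contains the third derived Lie subalgebra of $\FX$, and $J^{2^i}$ contains the $(3+i)$-th one. If the identity fails in $M_{1,1}(E)$, then $T^{(3)}\subset J$. Both assertions now follow from Theorem \ref{main}.
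\end{proof}

\begin{proof}[Proof of Theorem \ref{matrices}]
We use Lewin's theorem \cite{Lewin74}: if $U,U'$ are ideals of $\FX$ and $y_1,y_2,\dots$ freely generate a bimodule over $\FX/U$ and $\FX/U'$, then the homomorphism
\[
x_i\mapsto\begin{pmatrix}x_i+U&y_i\\0&x_i+U'\end{pmatrix}
\]
has kernel $UU'$. Apply it to generic block triangular matrices over a free supercommutative algebra, taking independent even indeterminates in the off-diagonal blocks. By induction on $t$ we get
\begin{equation}\label{lewin}
\Id(M_{dt}(E))\subset\Id(M_d(E))^t,\qquad\Id(M_{dt}(F))\subset\Id(M_d(F))^t .
\end{equation}

Consider an algebra from $\mathcal K$ whose matrices have size $n$. Suitable Grassmann multiples of the matrix units $e_{11},e_{12},e_{23},\dots,e_{n-1,n}$ have a nonzero product in exactly one order, so the algebra has no identity of degree at most $n$. Hence $n<d$ for all algebras from $\mathcal K$ that satisfy $I$.

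i) It follows that $\Id(M_d(E))\subset\sqrt I$. The algebra $E$ satisfies no standard identity, and it embeds in $M_a(E)$ and in $M_{a,b}(E)$ for $b\ge1$. So if $I$ contains a standard polynomial, then $\Id(M_d(F))\subset\sqrt I$. It remains to combine (\ref{lewin}) with Theorem \ref{main}.

ii) Let $a\ge0$ be the largest integer such that $M_a(F)$ satisfies $I$, where $M_0(F)=0$. Let $Q$ be the ideal of identities of $M_a(F)$ in $F\langle x_1,\dots,x_r\rangle^+$. The algebra of generic matrices is semiprimitive, so the Jacobson radical in question lies in the image of $Q$.

Take an algebra from $\mathcal K$ that satisfies $I$, and take $r$ of its generic matrices over a free supercommutative algebra. They involve fewer than $rd^2$ odd indeterminates. Modulo these indeterminates they are block diagonal, with commuting entries and blocks of size at most $a$. So the elements of $Q$ evaluate to matrices whose entries lie in the ideal generated by the odd indeterminates, and a product of $rd^2$ such matrices is zero. Thus $Q^{rd^2}\subset\sqrt I$, and $Q^{rd^2\beta(d)}\subset I$ by Theorem \ref{main}.

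iii) Since $a<d$, it follows from (\ref{lewin}) that all values in $F\langle x_1,\dots,x_r\rangle^+$ of the identities of $M_s(F)$ lie in $Q^{rd^2\beta(d)}\subset I$. Hence these identities hold in $R$.
\end{proof}

\bigskip
\noindent
\textbf{Remarks.}
1. A counting argument shows that for large $n$ there is an $n$-Engel associative algebra of Lie nilpotency class at least $t=\lfloor n^2/8\rfloor$. The multilinear consequences of degree $t$ of the Engel identity are spanned by the polynomials
\[
\sum_{\sigma\in S_n}a\,[w_0,w_{\sigma(1)},\dots,w_{\sigma(n)}]\,b,
\]
where $aw_0\cdots w_nb$ is a multilinear word and the words $w_i$ are nonempty. There are at most $t!\binom{t+1}{n+2}/n!$ such polynomials. For large $n$ this number is less than $(t-1)!$, because $e^2<8$. Since the multilinear commutators of length $t$ span a space of dimension $(t-1)!$, the identity $[x_1,\dots,x_t]=0$ is not a consequence.

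2. The proof of Theorem \ref{main} does not use Theorem \ref{kemer} or the finite basis theorem, and so it gives a new proof of Theorem \ref{kemer}. Indeed, only finitely many algebras from $\mathcal K$ satisfy a given nonzero identity, so every nonzero T-ideal contains a finitely generated T-ideal with the same radical.

3. The hypothesis on the generators of $I$ cannot be weakened to the existence of one identity of degree $d$. The T-ideal generated by $[x_1,x_2]$ and $x_1\cdots x_t$ has radical $\FX^+$, whose nilpotency index modulo this T-ideal is $t$.

\begin{thebibliography}{99}

\bibitem{AR86} S.I. Adian, N.N. Repin, An exponential lower bound for the nilpotency class of Engel Lie algebras (Russian), Mat. Zametki 39 (1986), 444--452.

\bibitem{AmR82} S.A. Amitsur, A. Regev, PI-algebras and their cocharacters, J. Algebra 78 (1982), 248--254.

\bibitem{BJ13} A. Bapat, D. Jordan, Lower central series of free algebras in symmetric tensor categories, J. Algebra 373 (2013), 299--311.

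\bibitem{BK12} A.Ya. Belov, M.I. Kharitonov, Subexponential estimates in Shirshov's theorem on height, Sb. Math. 203 (2012), 534--553.

\bibitem{BR87} A. Berele, A. Regev, Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras, Adv. Math. 64 (1987), 118--175.

\bibitem{Braun84} A. Braun, The nilpotency of the radical in a finitely generated P.I. ring, J. Algebra 89 (1984), 375--396.

\bibitem{Brownawell87} W.D. Brownawell, Bounds for the degrees in the Nullstellensatz, Ann. of Math. 126 (1987), 577--591.

\bibitem{Brundan03} J. Brundan, Kazhdan--Lusztig polynomials and character formulae for the Lie superalgebra $\mathfrak{gl}(m|n)$, J. Amer. Math. Soc. 16 (2003), 185--231.

\bibitem{DK17} G. Deryabina, A. Krasilnikov, Products of commutators in a Lie nilpotent associative algebra, J. Algebra 469 (2017), 84--95.

\bibitem{Domokos18} M. Domokos, Polynomial bound for the nilpotency index of finitely generated nil algebras, Algebra Number Theory 12 (2018), 1233--1242.

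\bibitem{EKM09} P. Etingof, J. Kim, X. Ma, On universal Lie nilpotent associative algebras, J. Algebra 321 (2009), 697--703; arXiv:0805.1909.

\bibitem{GZ05} A. Giambruno, M. Zaicev, Polynomial Identities and Asymptotic Methods, Math. Surveys Monogr. 122, Amer. Math. Soc., 2005.

\bibitem{Goel26} D. Goel, Improving Razmyslov's (1974) bound: the Nagata--Higman index is at most $n^2-2$ for $n\ge3$, arXiv:2611.26641.

\bibitem{HS06} C. Huneke, I. Swanson, Integral Closure of Ideals, Rings, and Modules, London Math. Soc. Lecture Note Ser. 336, Cambridge Univ. Press, 2006.

\bibitem{Kac78} V.G. Kac, Representations of classical Lie superalgebras, in: Lecture Notes in Math. 676, Springer, 1978, 597--626.

\bibitem{KKR16} A. Kanel-Belov, Y. Karasik, L.H. Rowen, Computational Aspects of Polynomial Identities, Vol. 1: Kemer's Theorems, 2nd ed., CRC Press, 2016.

\bibitem{Kemer80a} A.R. Kemer, Nonmatrix varieties, Algebra and Logic 19 (1980), 157--178.

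\bibitem{Kemer80b} A.R. Kemer, Capelli identities and nilpotency of the radical of a finitely generated PI-algebra, Soviet Math. Dokl. 22 (1980), 750--753.

\bibitem{Kemer85} A.R. Kemer, Varieties and $\mathbb Z_2$-graded algebras, Math. USSR-Izv. 25 (1985), 359--374.

\bibitem{Kemer91} A.R. Kemer, Ideals of Identities of Associative Algebras, Transl. Math. Monogr. 87, Amer. Math. Soc., 1991.

\bibitem{Kirwan85} F.C. Kirwan, Partial desingularisations of quotients of nonsingular varieties and their Betti numbers, Ann. of Math. 122 (1985), 41--85.

\bibitem{Kuzmin75} E.N. Kuzmin, On the Nagata--Higman theorem (Russian), in: Mathematical Structures, Computational Mathematics, Mathematical Modelling, Sofia, 1975, 101--107.

\bibitem{Lewin74} J. Lewin, A matrix representation for associative algebras. I, Trans. Amer. Math. Soc. 188 (1974), 293--308.

\bibitem{LS81} J. Lipman, A. Sathaye, Jacobian ideals and a theorem of Brian\c con--Skoda, Michigan Math. J. 28 (1981), 199--222.

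\bibitem{OV96} A. Okounkov, A. Vershik, A new approach to representation theory of symmetric groups, Selecta Math. 2 (1996), 581--605.

\bibitem{Razmyslov74a} Yu.P. Razmyslov, The Jacobson radical in PI-algebras, Algebra and Logic 13 (1974), 192--204.

\bibitem{Razmyslov74b} Yu.P. Razmyslov, Trace identities of full matrix algebras over a field of characteristic zero, Math. USSR-Izv. 8 (1974), 727--760.

\bibitem{Sergeev85} A.N. Sergeev, The tensor algebra of the identity representation as a module over the Lie superalgebras $\mathfrak{Gl}(n,m)$ and $Q(n)$, Math. USSR-Sb. 51 (1985), 419--427.

\bibitem{Zelmanov88} E.I. Zelmanov, Engel Lie algebras, Siberian Math. J. 29 (1988), 777--781.

\bibitem{Zubrilin95} K.A. Zubrilin, Algebras satisfying Capelli identities, Sb. Math. 186 (1995), 359--370.

\end{thebibliography}

\end{document}
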